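\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Div}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
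\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Counting extensions in several variables]{Counting $S_n$-extensions of function fields in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count degree $n$ extensions of $\FF_q(x_1,\dots,x_m)$ with Galois group $S_n$ by the degree of the discriminant, in characteristic $p>2n$. For $m=1$ this is the subject of the conjectures of Malle and Bhargava. For every $n\geq3$, and every $m$ that is large in terms of $n$, we prove an asymptotic formula. It shows that almost all such extensions are monogenic, and that their Frobenius elements are not equidistributed in $S_n$. For every $m\geq2$ we determine the logarithm of the count up to a factor $m(m+1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

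The purpose of this paper is to carry the problem of counting field extensions by discriminant from global fields to function fields in several variables. Geometrically, the problem is to count branched covers of $\PP^m$ over a fixed finite field. We solve it for $S_n$-covers of every degree $n$ once $m$ is large (cf.\ Theorem~\ref{thm:main} below), and we find that the answer is of a different nature from the one in dimension one. A single explicit family accounts for almost all extensions, and the local statistics are those of a random polynomial rather than a random permutation (cf.\ Corollary~\ref{cor:local}). In every dimension $m\geq2$ we obtain upper and lower bounds whose exponents differ by a factor independent of $n$ and $q$ (cf.\ Theorem~\ref{thm:alldim}).

Over a global field, the number of $S_n$-extensions is predicted by Malle \cite{Malle} and, with an explicit constant, by Bhargava \cite{BhMass}. Asymptotic formulas are known for $n\leq5$ \cite{DH,DW,Bh4,Bh5,BSWglobal}. Over $\FF_q(x)$, with $q$ large and prime to $n!$, Ellenberg--Tran--Westerland \cite{ETW} proved the upper bound in the weak form of Malle's conjecture, and Landesman--Levy \cite{LL} proved a version of Bhargava's conjecture for all $n$; see also Santens \cite{Santens}. In higher dimension there are finiteness theorems of Hermite--Minkowski type \cite{HH}, but we know of no earlier asymptotic formula for $S_n$-extensions, even for $n=3$.

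We now state the results precisely. Throughout, $n\geq3$, $m\geq2$, and $\FF_q$ has characteristic $p>2n$.

\subsection{The asymptotic formula}
Let $K=\FF_q(x_1,\dots,x_m)$. An extension $L/K$ of degree $n$ determines a finite map $Y\to\PP^m$, where $Y$ is the normalization of $\PP^m$ in $L$. The discriminant of this map is an effective divisor on $\PP^m$, whose degree we denote by $B_Y$. We write $N_n(B)$ for the number of isomorphism classes of degree $n$ extensions $L/K$ whose Galois closure has group $S_n$ and for which $B_Y\leq B$.

The simplest extensions are defined by polynomials
\begin{equation}\label{eq:poly}
P(Z)=Z^n+a_2Z^{n-2}+\dots+a_n,\qquad a_i\in H^0\big(\PP^m_{\FF_q},\Oc(ik)\big).
\end{equation}
If the discriminant of $P$ is squarefree, then $Y$ is the hypersurface $P=0$ in the total space of $\Oc(k)$, and $B_Y=n(n-1)k$. Put $h(x)=\binom{x+m}{m}$.

\begin{maintheorem}\label{thm:main}
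Suppose that $m\geq(2n)^{15}$. As the integer $k$ tends to infinity,
\[ N_n\big(n(n-1)k\big)\sim\frac{q^{\,h(2k)+h(3k)+\dots+h(nk)}}{q-1}, \]
and the proportion of these extensions that are defined by a polynomial \eqref{eq:poly} with squarefree discriminant tends to $1$. In particular, as $B\to\infty$,
\[ \log_qN_n(B)=\frac{2^m+3^m+\dots+n^m}{m!\,n^m(n-1)^m}\,B^m+O(B^{m-1}). \]
\end{maintheorem}

\begin{remark}
For $m=1$ the polynomials \eqref{eq:poly} give about $q^{(1/2+1/n)B}$ extensions, out of an expected total of order $q^B$; see \cite{BSWsqfree} for the corresponding count over $\QQ$. Thus a family that should be negligible in dimension one is dominant in large dimension. The closest geometric statement we know is Lazarsfeld's theorem that smooth triple covers of complex $\PP^m$, $m\geq4$, embed in line bundles \cite{Lazarsfeld}. In our problem $n$ is arbitrary and $Y$ may have arbitrary normal singularities.
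\end{remark}

\begin{remark}
No lower bound on $q$ is needed beyond $p>2n$. We have not tried to optimize the bound on $m$, but the method does require $m$ to be large. We do not know for which small $m\geq2$ the formula holds.
\end{remark}

\subsection{Splitting of closed points}
Theorem~\ref{thm:main} determines the local behavior of a random extension.

\begin{maincorollary}\label{cor:local}
Suppose that $m\geq(2n)^{15}$, and choose $L$ uniformly among the extensions counted by $N_n(n(n-1)k)$. As $k\to\infty$, the fibers of $Y$ over any finite set of closed points of $\PP^m$ become independent. The fiber over a point with residue field $\FF_Q$ converges in distribution to $\operatorname{Spec}\FF_Q[Z]/(P)$, where $P$ is a uniformly random monic polynomial of degree $n$ over $\FF_Q$.
\end{maincorollary}

\begin{example}
Take $n=3$. Conditionally on being unramified, a point with residue field $\FF_Q$ splits completely with limiting probability $\frac16(1-\frac2Q)$. In dimension one the corresponding probability is $\frac16$. For general $n$, the distribution of Frobenius is the splitting measure of Lagarias--Weiss \cite{LW}.
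\end{example}

\subsection{Bounds in every dimension}
Part of the argument needs no hypothesis on $m$.

\begin{maintheorem}\label{thm:alldim}
For every $m\geq2$, as $B\to\infty$,
\[ \frac{1-o(1)}{(m+1)!}\cdot\frac{B^m}{(n-1)^{m-1}}\ \leq\ \log_qN_n(B)\ \leq\ \frac{1+o(1)}{(m-1)!}\cdot\frac{B^m}{(n-1)^{m-1}}. \]
\end{maintheorem}

\begin{remark}
The classical way to bound the number of fields, due to Schmidt \cite{Schmidt}, is to count the minimal polynomials of small generators. Lemma~\ref{lem:syzygy} below supplies a generator of degree $B/2$. The resulting bound for $\log_qN_n(B)$ has a leading constant that grows like $n^{m+1}$, whereas by Theorem~\ref{thm:alldim} the true constant decays like $n^{1-m}$.
\end{remark}

\subsection{Sketch of proofs of Theorems \ref{thm:main} and \ref{thm:alldim}}
Up to a negligible ambiguity, a cover is determined by the equation $\Delta$ of its branch divisor. We bound the number of possible $\Delta$ by showing that $\Delta$ is determined by a short Taylor expansion along a linear subspace.

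Suppose that two different covers agree to order $j$ along a line. The Hodge index theorem on their fiber product gives $j\leq B/(n-1)$, and this leads to Theorem~\ref{thm:alldim}. Similar uses of the Hodge index theorem appear in Nori's weak Lefschetz theorem \cite{Nori} and in Kulikov's work on Chisini's conjecture \cite{Kulikov}. The inequality is sharp, as one sees by changing $a_n$ in \eqref{eq:poly}.

The main step is a stability statement for this inequality. If two different covers agree along a \emph{plane} to an order close to $B/(n-1)$, then they have a generator of degree close to $B/(n(n-1))$. To prove it we turn the difference of the two covers into an $n\times n$ matrix $(\varphi_{il})$ of rational functions on a Galois closure. A degree count shows that this matrix satisfies a Yang--Baxter equation, which forces $\varphi_{il}=\nu_l/(z_i-z_l)$ for a generator $z$. Saving a fixed proportion of $j$ saves a factor exponential in $m$ in the number of Taylor coefficients. So for large $m$ only covers with a small generator contribute, and these can be counted directly.

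Over a fixed finite field there need not be any line or plane in general position with respect to a given cover. We therefore work with unions of Galois conjugate lines or planes, which we call grids.

\subsection{Outline}
Section~\ref{sec:covers} collects facts about covers and introduces an ideal that records first-order deformations of the branch divisor. In Section~\ref{sec:rigid} we construct a small generator from such deformations. In Section~\ref{sec:grids} we construct grids and compare two covers along them. The main results are proved in Section~\ref{sec:proofs}.

\subsection{Notation}
We put $\KK=\overline{\FF}_q$, $X=\PP^m_\KK$ and $S=\KK[x_0,\dots,x_m]$. We write $H$ for the hyperplane class and its pullbacks. A \emph{general} object is one in a suitable dense open subset of its parameter space. Implied constants may depend on $n$, $m$ and $q$.

\section{Covers of projective space}\label{sec:covers}
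This section fixes our notation for covers and records three facts: their local form, a presentation of their structure sheaf, and the definition of the ideal $\Jc$.

\subsection{Local structure}
A \emph{cover} is a finite map $f\colon Y\to X$ of degree $n$ with $Y$ normal and integral. It is separable and tame because $p>n$. We call it \emph{$2$-transitive} if its monodromy group is. The sheaf $\Ac=f_*\Oc_Y$ is reflexive, with determinant $\Oc(-B_Y/2)$. It splits as $\Oc\oplus\Ac_0$, where $\Ac_0$ is the kernel of the trace. We put
\[ k_Y=\frac{B_Y}{n(n-1)}\in\QQ_{>0}. \]
Let $D=\sum_\alpha D_\alpha$ be the reduced branch divisor, with equation $\Delta=\prod_\alpha\Delta_\alpha$ of degree $b\leq B_Y$.

Let $O$ be the strict henselization of $X$ at a point, not necessarily closed, of the smooth locus of $D$. By Abhyankar's lemma,
\begin{equation}\label{eq:local}
\Ac\otimes O\cong\prod O[u]/(u^e-\Delta),
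\end{equation}
where $e$ runs over the cycle lengths of a generator of inertia. The multiplicity of $D_\alpha$ in the discriminant is $\sum(e-1)$. Let $w_\alpha$ be this multiplicity times $\deg D_\alpha$, so that $\sum w_\alpha=B_Y$. For a set $I$ of indices we put $w(I)=\sum_{\alpha\in I}w_\alpha$ and $\Delta_I=\prod_{\alpha\in I}\Delta_\alpha$.

\begin{lemma}\label{lem:line}
If $\Delta$ is squarefree on a line $\ell$, then the restriction of $Y$ to $\ell$ has the same monodromy group as $Y$. At most $(n!)^b$ covers have branch divisor $D$.
\end{lemma}
\begin{proof}
Take a Galois cover of $X$ of degree prime to $p$ that is unramified outside $D$. The preimage of $\ell$ is connected by \cite[Th\'eor\`eme 7.1]{Jouanolou} and smooth by Abhyankar's lemma, so it is irreducible. Hence $\pi_1(\ell\setminus D)\to\pi_1(X\setminus D)$ is surjective on maximal prime-to-$p$ quotients. The first of these quotients is topologically generated by $b$ elements.
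\end{proof}

The next lemma is a weak form, for normal covers, of Lazarsfeld's global generation theorem \cite{Lazarsfeld}. The use of Frobenius follows Keeler \cite{Keeler}.

\begin{lemma}\label{lem:syzygy}
The sheaf $\Ac$ is the kernel of a map $\Oc^{n+1}\to\Oc(B_Y/2)$.
\end{lemma}
\begin{proof}
Let $\mathrm{Fr}$ be the Frobenius map. For $1\leq i\leq m$ and $s\gg0$,
\[ H^i\big(X,(f_*\mathrm{Fr}^s_*\omega_Y)(m+1-i)\big)=H^i\big(Y,\omega_Y(p^s(m+1-i)H)\big)=0. \]
So $(f_*\mathrm{Fr}^s_*\omega_Y)(m+1)$ is $0$-regular, hence globally generated. The trace of Frobenius maps it to $(f_*\omega_Y)(m+1)=\Ac^\vee$, surjectively outside the singular locus of $D$. Therefore $n+1$ general sections generate $\Ac^\vee$ in codimension one. The kernel of $\Oc^{n+1}\to\Ac^\vee$ is reflexive of rank one, and comparing determinants shows that it is $\Oc(-B_Y/2)$. Now dualize.
\end{proof}

\subsection{The ideal of first-order deformations}\label{subsec:ideal}
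In the coordinates \eqref{eq:local}, let $\varrho$ be the $O$-linear endomorphism given by
\[ \varrho(u^c)=\tfrac ce\,u^c\qquad(0\leq c<e). \]
Choose a vector field $\partial$ on $\operatorname{Spec}S$ with constant coefficients such that $\dot\Delta=\partial\Delta$ is prime to $\Delta$. Let $A=\bigoplus_dH^0(\Ac(d))$. By \eqref{eq:local}, the derivation $\Delta\partial$ preserves $A$ in codimension one, hence everywhere. It induces an $S$-linear endomorphism $\Theta$ of $A/\Delta A$, which equals $\dot\Delta\varrho$ over the smooth locus of $D$. Thus $\Res=\Theta/\dot\Delta$ is a rational endomorphism of $\Ac|_D$ that agrees with $\varrho$ over that locus.

We define sheaves $\Mc$, $\Nc$ and an ideal $\Jc$ by the exact sequence
\begin{equation}\label{eq:J}
0\to\Oc/\Jc\xrightarrow{\ 1\mapsto\Theta\ }\Mc\to\Nc\to0,\qquad\Mc=\big(\mathcal{E}nd(\Ac|_D)/\dot\Delta\big)(b-1).
\end{equation}
The ideal $\Jc$ contains $\Delta$ and $\dot\Delta$. Where $\Ac$ is locally free, a function $G$ lies in $\Jc$ if and only if $G\cdot\Res$ lifts locally to an endomorphism of $\Ac$. Informally, such a $G$ is the variation of $\Delta$ in a first-order deformation of the cover. We put $\Jc_I=\Jc+(\Delta_I)$.

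\section{Rigid components and small generators}\label{sec:rigid}
Here we show that if most of the branch divisor of a cover moves in deformations of nearly the lowest possible degree, then the cover has a small generator. The result is Theorem~\ref{thm:structure}. Set
\[ \varepsilon=\frac1{6n^6},\qquad\eta=\frac{\varepsilon^2}{4n^2}. \]

\begin{definition}
A cover is \emph{nearly monogenic} if $\Ac_0(d)$ has a nonzero section for some $d\leq(1+\frac1{2n})k_Y$. For an integer $j$, a set $I$ of components of $D$ is \emph{$j$-rigid} if, for a general plane $\Pi\subset X$, every section of $\Jc_I\Oc_\Pi(b-j)$ is divisible by $\Delta_I$.
\end{definition}

The empty set is always $j$-rigid.

\begin{theorem}\label{thm:structure}
Let $Y$ be a $2$-transitive cover that is not nearly monogenic, and let $j\geq(1-\eta)nk_Y$. Then there is a $j$-rigid set $I$ with $w(I)>2\eta B_Y$.
\end{theorem}

\subsection{Two lemmas}
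On a normal surface $T$ that is finite over a plane, we use Mumford's intersection numbers of Weil divisors \cite{Mumford}, divided by the degree of $T$ over the plane. Then $H^2=1$, and intersection numbers are unchanged by finite pullback. We use the following standard facts, which are obtained on a resolution.
\begin{itemize}
\item Every divisor $E$ satisfies $E^2\leq(E\cdot H)^2$.
\item If $E^2>0$ and $E\cdot H>0$, then $E$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor.
\item The intersection number of two distinct curves is a sum of non-negative local terms. These terms extend linearly, and for a principal divisor they are given by orders of vanishing.
\end{itemize}

The first lemma adapts a Frobenius argument for Kodaira vanishing that goes back to Szpiro \cite{Szpiro}.

\begin{lemma}\label{lem:vanishing}
Let $T\to\PP^2$ be a finite separable map from a normal integral surface, with ramification divisor $R_T$. Let $M$ be the sum of an integral divisor and an effective $\QQ$-divisor $N$. Suppose that $M\sim_\QQ-\mu H$, where
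\[ p\,(\mu-N\cdot H)>R_T\cdot H. \]
Then $H^1(T,\Oc(\lfloor M\rfloor))=0$.
\end{lemma}
\begin{proof}
The sheaves $\Oc(\lfloor p^sM\rfloor)$ are increasingly negative twists of finitely many reflexive sheaves. These have depth two, so $H^1(\Oc(\lfloor p^sM\rfloor))=0$ for $s\gg0$. The hypotheses are preserved on replacing $(M,N)$ by $(pM,pN)$. It therefore suffices to show that the $p$-th power map $H^1(\Oc(\lfloor M\rfloor))\to H^1(\Oc(\lfloor pM\rfloor))$ is injective.

Let $(c_{\beta\gamma})$ be a \v Cech cocycle with $c_{\beta\gamma}^p=g_\beta-g_\gamma$, where the $g_\beta$ are local sections of $\Oc(\lfloor pM\rfloor)$. The forms $dg_\beta$ glue to a rational form $\omega$. Consider a prime divisor, and let $c$ be its coefficient in $\lfloor pM\rfloor$. If $p\mid c$, then $\omega$ has a pole of order at most $c$ there. Otherwise the order is at most $c+1$, and the coefficient in $pN$ is at least $1$. So the poles of $\omega$ are bounded by $p(M+N)$.

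Since $\Omega_{\PP^2}\subset\Oc(-1)^3$, we have $\Omega_T\subset\Oc(R_T-H)^3$ in codimension one. By hypothesis $R_T-H+p(M+N)$ has negative degree, so $\omega=0$. Hence $g_\beta=y_\beta^p$ for sections $y_\beta$ of $\Oc(\lfloor M\rfloor)$, and $c_{\beta\gamma}=y_\beta-y_\gamma$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $Y$ be $2$-transitive and let $d=\lfloor(1+\frac1{2n})k_Y\rfloor$. If $\Ac_0(d)$ has a nonzero section on a general plane, then $Y$ is nearly monogenic.
\end{lemma}
\begin{proof}
We first show that on a general line $\ell$ the sections of $\Ac_0(d)$ span a subsheaf of rank at most one. Suppose that $z$ and $y$ are sections that are independent over $\KK(\ell)$. The monodromy over $\ell$ is primitive, so $z$ generates the extension, and $y$ is a polynomial in $z$ of some degree $c$ with $2\leq c\leq n-1$. Then
\[ 1,z,\dots,z^{c-1},\ y,yz,\dots,yz^{n-1-c} \]
is a basis of the extension. Taking determinants gives
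\[ \tbinom n2k_Y\leq\Big(\tbinom n2-(c-1)(n-c)\Big)d\leq\Big(\tbinom n2-(n-2)\Big)\Big(1+\frac1{2n}\Big)k_Y, \]
which is false for $n\geq3$.

Now take a general flag $x\in\ell\subset\Pi$. The sections on $\ell$ and the sections on $\Pi$ span the same line in the fiber of $\Ac_0$ at $x$. This line is thus a rational function of $(x,\ell)$ and also of $(x,\Pi)$. Any two lines through $x$ are coplanar, so it depends only on $x$. It defines a saturated subsheaf $\Oc(-d')\subset\Ac_0$ on $X$, and restriction to $\ell$ shows that $d'\leq d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
Assume that every $j$-rigid set has $w(I)\leq2\eta B_Y$. We will verify the hypothesis of Lemma~\ref{lem:glue}. Write $k=k_Y$ and $\theta=\varepsilon k$.

Fix a general plane $\Pi$. Then $\Ac$ is locally free along $\Pi$, the curves $D_\alpha\cap\Pi$ are integral and distinct, and $Y\times_X\Pi$ is normal with the same monodromy group. For the rest of this section, $Y$, $\Ac$, $D$ and $\Jc$ denote the restrictions to $\Pi$, and $L=\KK(Y)$.

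Let $W\to\Pi$ be the Galois closure. For $y\in L$, let $y_1,\dots,y_n\in\KK(W)$ be its conjugates. Let $R_l$ be the pullback of the ramification divisor of $Y$ under the $l$-th map $W\to Y$. For $i\neq l$, let $R_{il}$ be the divisorial part of the ideal generated by the $y_i-y_l$ with $y\in\Ac$.

For a prime divisor of $W$, let $v$ be its valuation, scaled to have value group $\ZZ$ on $\KK(\Pi)$. We scale multiplicities of divisors in the same way. Write $i\sim l$ if $i$ and $l$ lie in the same cycle of inertia, and let $e$ be the length of the cycle containing $l$. By \eqref{eq:local},
\[ v(R_l)=1-\frac1e,\qquad v(R_{il})=\begin{cases}1/e&\text{if }i\sim l,\\0&\text{otherwise.}\end{cases} \]
Thus $R_l=\sum_{i\neq l}R_{il}$, and $2$-transitivity gives
\begin{equation}\label{eq:degrees}
R_l\cdot H=(n-1)k,\qquad R_{il}\cdot H=k,\qquad R_l\cdot R_{il}=\frac{R_l^2}{n-1}.
\end{equation}
Likewise, the part of $R_{il}$ lying over $D_\alpha$ has degree $kw_\alpha/B_Y$.

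A $\KK(\Pi)$-linear endomorphism $\chi$ of $L$ has a matrix, defined by $\chi(y)_i=\sum_l\chi_{il}y_l$. The dual of $\Ac$ is the inverse different. So if $\chi$ preserves $\Ac$ at the prime below $v$, then
\begin{equation}\label{eq:regular}
v(\chi_{il})\geq-v(R_l),\qquad v(\chi_{il}-\chi_{i'l})\geq-v(R_l)+v(R_{ii'}).
\end{equation}
The off-diagonal entries of $\varrho$ vanish unless $i\sim l$, in which case they are the nonzero constants
\begin{equation}\label{eq:rho}
\varrho_{il}=\frac1e\sum_{c=0}^{e-1}\frac ce\Big(\frac{u_i}{u_l}\Big)^c=\frac{u_l}{e\,(u_i-u_l)}.
\end{equation}
At unramified primes we put $\varrho=0$. If $G$ is a local section of $\Jc$ and $\psi$ is a local lift of $G\cdot\Res$, then $(\psi-G\varrho)/\Delta$ satisfies \eqref{eq:regular}.

\subsubsection*{Step 1: sections of $\Jc$}
Let $I_0$ be the set of all components. If $I_s$ is not $j$-rigid, choose a section $G_s$ of $\Jc_{I_s}(b-j)$ that is not divisible by $\Delta_{I_s}$, and put $I_{s+1}=\{\alpha\in I_s:\Delta_\alpha\mid G_s\}$. The process ends at a $j$-rigid set $I$, and $w(I)\leq2\eta B_Y$ by assumption. We draw two conclusions.
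\begin{enumerate}
\item[(a)] For each $\alpha\notin I$ there is a section of $(\Jc+(\Delta_\alpha))(b-j)$ that does not vanish on $D_\alpha$.
\item[(b)] Put $j'=j-\lfloor\varepsilon B_Y\rfloor$. There is a section $G$ of $\Jc(b-j')$ such that the components on which $G$ does not vanish have total weight greater than $\varepsilon B_Y$.
\end{enumerate}
The first is clear. For the second, consider those $s$ with $w(I_0\setminus I_s)\leq\varepsilon B_Y$. For each of them $G_s\Delta/\Delta_{I_s}$ is a section of $\Jc$ of degree at most $b-j'$, and it is nonzero on the components in $I_s\setminus I_{s+1}$. Take for $G$ a general combination of these sections, with forms as coefficients. Note that
\begin{equation}\label{eq:jprime}
j'\geq(1-\eta)nk-n(n-1)\theta\geq nk-n^2\theta.
\end{equation}

\subsubsection*{Step 2: intersection numbers}
Let $D_W$ be the pullback of $D$. The divisor $D_W-R_2-R_{12}$ has no component in common with $R_{12}$. Let $Q$ be a component of $R_{12}$ over $D_\alpha$, with $\alpha\notin I$, and let $G'$ be the section given by (a).

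Near any point of $D_\alpha$, the section $G'$ is congruent modulo $\Delta_\alpha$ to a local section of $\Jc$. Let $\psi$ be a corresponding lift. By \eqref{eq:regular} and \eqref{eq:rho}, we have $\Div(\psi_{12})\geq D_W-R_2-R_{12}$, and $\psi_{12}|_Q$ is a nonzero constant times $G'|_Q$. So at each point of $Q$, the local intersection number of $Q$ with $\Div(G')$ is at least that with $D_W-R_2-R_{12}$. Summing over the points gives $(b-j)H\cdot Q\geq(bH-R_2-R_{12})\cdot Q$, that is,
\[ (R_2+R_{12})\cdot Q\geq j\,H\cdot Q. \]
For $\alpha\in I$ the same argument with $G'=\dot\Delta$ gives $(R_2+R_{12})\cdot Q\geq0$. Summing over $Q$ and using \eqref{eq:degrees}, we find
\[ \frac{R_2^2}{n-1}+R_{12}^2\geq(1-2\eta)jk\geq(1-3\eta)nk^2. \]
On the other hand $R_2^2\leq(n-1)^2k^2$ and $R_{12}^2\leq k^2$. Since $\theta^2=4\eta n^2k^2$, it follows that
\[ R_2^2>(n-1)^2k^2-\theta^2,\qquad R_{12}^2>k^2-\theta^2. \]

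Write $W_{12}$ for the quotient of $W$ by the subgroup fixing $1$ and $2$, and similarly for other sets of indices. By the last display, the two classes on the right below have positive square. So there are effective $\QQ$-divisors
\[ N_2\sim_\QQ\big((n-1)k+\theta\big)H-R_2\ \text{ on }W_2,\qquad N_{12}\sim_\QQ R_{12}-(k-\theta)H\ \text{ on }W_{12}, \]
each of degree $\theta$. Let $N_l$ and $N_{il}$ be their conjugates, and let $N$ be the sum of all of these on $W$. Then $N\cdot H=n^2\theta$.

\subsubsection*{Step 3: a global matrix}
Take $G$ as in (b), with local lifts $\psi$. The local sections $\psi/\Delta$ differ from each other by sections of $\mathcal{E}nd(\Ac)(-j')$. Their $(1,2)$ entries therefore define a class in $H^1(W_{12},\Oc(R_2-j'H))$.

We apply Lemma~\ref{lem:vanishing} on $W_{12}$ to $M=R_2-j'H+N_2$. The ramification divisor is at most $R_1+R_2$, so its degree is at most $2(n-1)k$. By \eqref{eq:jprime},
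\[ \mu-N_2\cdot H\geq k-(n^2+2)\theta\geq(1-\tfrac1n)k, \]
so the hypothesis of the lemma holds because $p>2n$. We obtain a rational section $\varphi_{12}$ of $\Oc(-j')$ on $W_{12}$ that differs locally from $\psi_{12}/\Delta$ by a section with poles bounded by $R_2+N_2$. Let $\varphi_{il}$, for $i\neq l$, be its conjugates.

Next we apply the lemma on $W_{123}$ to $M=R_3-R_{12}-j'H+N_3+N_{12}$. Here the ramification divisor has degree at most $3(n-1)k$, and $\mu-(N_3+N_{12})\cdot H\geq2(1-\frac1n)k$. We obtain a rational section that differs locally from $(\psi_{13}-\psi_{23})/\Delta$ by a section with poles bounded by $R_3-R_{12}+N_3+N_{12}$. It equals $\varphi_{13}-\varphi_{23}$, since $R_3+N_3+N_{12}-j'H$ has negative degree. The same applies to any three distinct indices.

In summary, at every prime of $W$ we can write $\varphi_{il}=(G/\Delta)\varrho_{il}+\chi_{il}$, where for distinct $i,i',l$,
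\begin{equation}\label{eq:error}
v(\chi_{il})\geq-v(R_l+N),\qquad v(\chi_{il}-\chi_{i'l})\geq-v(R_l+N)+v(R_{ii'}).
\end{equation}

The $\varphi_{il}$ are nonzero. Indeed, if $\varphi_{12}=0$, then $N_2$ would contain the part of $R_{12}$ on which $G$ does not vanish, and by (b) this part has degree greater than $\theta$. So we may define the divisors
\[ E_{il}=\Div(\varphi_{il})+R_l+R_{il}+N. \]
They are effective by \eqref{eq:error}, and $E_{il}\cdot H\leq2n^2\theta$ by \eqref{eq:jprime}.

\subsubsection*{Step 4: the generator}
We claim that, for any three distinct indices, which we call $1,2,3$,
\begin{equation}\label{eq:YB}
\varphi_{12}\varphi_{23}+\varphi_{13}\varphi_{32}-\varphi_{12}\varphi_{13}=0.
\end{equation}
This is a scalar form of the associative Yang--Baxter equation (cf.\ \cite{Polishchuk}). Let $\Phi$ be the left-hand side. We check that $v(\Phi)\geq-v(R_2+R_3+R_{23}+2N)$ at each prime.
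\begin{itemize}
\item If $1\sim2\sim3$, then the entries \eqref{eq:rho} satisfy \eqref{eq:YB}. The terms in $(G/\Delta)^2$ therefore cancel, and the others obey the bound.
\item If $2\sim3$ and $1\not\sim2$, then $\varrho_{12}=\varrho_{13}=0$, and each term obeys the bound.
\item If $2\not\sim3$, then by symmetry we may assume that $1\not\sim3$. In this case $\Phi=\varphi_{12}(\chi_{23}-\chi_{13})+\chi_{13}\chi_{32}$, and \eqref{eq:error} applies.
\end{itemize}
The divisor $R_2+R_3+R_{23}+2N-2j'H$ has degree at most $-k+4n^2\theta<0$. Hence $\Phi=0$.

Trivialize $\Oc(1)$ at the generic point. Let $c_l\in\KK(W)^n$ be the vector with $l$-th entry $0$ and $i$-th entry $1/\varphi_{il}$ for $i\neq l$. Equation \eqref{eq:YB} says that
\[ \varphi_{ll'}c_{l'}+\varphi_{l'l}c_l=(1,\dots,1)\qquad(l\neq l'). \]
So the $c_l$ span a two-dimensional subspace of $\KK(W)^n=L\otimes\KK(W)$ that contains $1$. It is Galois stable, hence spanned by $1$ and some $z\in L$ of trace zero. Therefore
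\begin{equation}\label{eq:cauchy}
\varphi_{il}=\frac{\nu_l}{z_i-z_l}
\end{equation}
for suitable $\nu_l$. We scale $z$ so that it is a section of $\Ac_0(d)$ that is not divisible by any nonconstant form.

\subsubsection*{Step 5: the degree of the generator}
The divisors $F_{il}=F_{li}=\Div(z_i-z_l)-R_{il}$ are effective of degree $d-k$. By \eqref{eq:cauchy}, $E_{il}+F_{il}$ does not depend on $i$. Put $E=\sum_{i\neq l}E_{il}$. Then at each prime any two of the numbers $v(F_{il})$ differ by at most $2v(E)$. We claim that
\begin{equation}\label{eq:minF}
\min_{i\neq l}v(F_{il})\leq n\,v(E).
\end{equation}

Let $\tau=\min_lv(z_l)$. Our scaling of $z$ gives $\tau<1$. As $z$ has trace zero, $\tau$ is also the minimum of the $v(z_i-z_l)$. So \eqref{eq:minF} is clear if $\tau=0$ or $v(E)\geq1/n$. Assume that neither holds.

Choose $l$ with $v(z_l)=\tau$. Then $\tau=c/e$, where $e$ is the length of the cycle of $l$ and $0<c<e$. For $i\sim l$ put $\zeta=u_i/u_l$. For a unit $g$ independent of $i$,
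\[ z_i-z_l=g\,u_l^c(\zeta^c-1)+(\text{terms of larger valuation}). \]
If $\zeta$ is a primitive $e$-th root of unity, then $v(F_{il})=(c-1)/e$. An index $i'\not\sim l$ would have $v(F_{i'l})\geq c/e$, which would give $v(E_{il})\geq1/n$. So there is a single cycle, and $e=n$.

Now $v(E_{il})<1/n$ gives $v(\varphi_{il})<v(\chi_{il})$ for every $i\neq l$. So $\varphi_{il}$ has the same leading term as $(G/\Delta)\varrho_{il}$. By \eqref{eq:rho} and \eqref{eq:cauchy}, the polynomial $(\zeta^c-1)/(\zeta-1)$ takes the same value at all $n-1$ nontrivial $n$-th roots of unity. Its degree is $c-1\leq n-2$, so $c=1$. Thus $v(F_{il})=0$, which proves \eqref{eq:minF}.

It follows that $F_{12}\leq(n+2)E$, and so
\[ d-k\leq(n+2)\,n(n-1)\cdot2n^2\theta\leq3n^5\theta=\frac k{2n}. \]
By Lemma~\ref{lem:glue} the original cover is nearly monogenic. This contradiction proves Theorem~\ref{thm:structure}.\qed

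\section{Comparing covers along grids}\label{sec:grids}
We now construct curves and surfaces over $\FF_q$ that are in general position with respect to a given cover, and we study pairs of covers that agree to high order along them. In this section $B$ is large, $r=\lceil(\log B)^2\rceil$, $t$ is a positive integer, and $j=rt$. All covers satisfy $B_Y\leq B$. When planes are involved we assume that $m\geq3$ and that each cover comes with a chosen $j$-rigid set $I$.

\subsection{Good lines and planes}
A line is \emph{good} for $Y$ if $\Delta$ is squarefree on it. A plane $\Sigma$ is \emph{good} for $Y$ if:
\begin{enumerate}
\item $\Delta|_\Sigma$ is squarefree and prime to $\dot\Delta|_\Sigma$;
\item at every point of $\Sigma$ the sheaf $\Ac$ is free, and $\Nc$ and $\Oc/\Jc_I$ have projective dimension at most $2$;
\item every section of $\Jc_I\Oc_\Sigma(b-j)$ is divisible by $\Delta_I$.
\end{enumerate}

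\begin{lemma}\label{lem:good}
The lines, or the planes, that are not good for $Y$ lie on a hypersurface of degree $B^{O(1)}$ in the Grassmannian.
\end{lemma}
\begin{proof}
For lines we use the discriminant of $\Delta|_\ell$. For (1) we use this discriminant and the resultant of $\Delta|_\ell$ and $\dot\Delta|_\ell$, where $\ell$ is the intersection of $\Sigma$ with a fixed general hyperplane.

Call a graded $S$-module \emph{small} if it has a presentation whose size and degrees are $B^{O(1)}$. By Hermann's theorem \cite[\S3]{Aschenbrenner}, over a polynomial ring in a fixed number of variables over a field, the syzygies of a matrix are generated in degrees bounded by a polynomial in its size and in the degrees of its entries. So kernels and cokernels of maps of degree $B^{O(1)}$ between small modules are small, and so are $\operatorname{Hom}$ and $\operatorname{Ext}^i$ of small modules. By Lemma~\ref{lem:syzygy}, $A$ is small. Hence so are the modules defining $\Nc$, $\Jc_I$ and $\Oc/\Jc_I$.

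The points at which (2) fails form a closed set of codimension at least $3$. It is a union of supports of boundedly many small modules $\operatorname{Ext}^i(-,S)$. Taking Fitting ideals, we see that it lies in a complete intersection of three forms of degree $B^{O(1)}$. The planes meeting it are zeros of the Chow form of this complete intersection.

For (3) we work on an affine chart of the Grassmannian. An ideal in three variables generated in degrees at most $d$ has regularity at most $(2d)^2$ \cite{CS}. So there is $\rho=B^{O(1)}$ with the following property, for all $\Sigma$. A form of degree $b-j$ is a section of $\Jc_I\Oc_\Sigma(b-j)$ if and only if its products with all monomials of degree $\rho$ lie in the ideal of the restricted generators. The dimension of the space of sections is therefore determined by the ranks of two matrices of size $B^{O(1)}$, whose entries are polynomials of degree $B^{O(1)}$ on the chart. Outside the zeros of two minors it takes its general value. As $I$ is $j$-rigid, this value is the dimension of the space of multiples of $\Delta_I$.
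\end{proof}

\subsection{Grids}
\begin{definition}
Let $s\in\{1,2\}$. A \emph{grid} of dimension $s$ is a subscheme $V\subset X$ with ideal $\af=(F_1,\dots,F_{m-s})$, where each $F_i$ is defined over $\FF_q$ and is the product of the $r$ conjugates of a linear form over $\FF_{q^r}$. We require linear independence for every set of factors that consists of one from each $F_i$, together with a second one from at most two of the $F_i$.

Thus $V$ is a reduced complete intersection, made up of $r^{m-s}$ linear spaces. It is \emph{adapted} to $Y$ if all of these are good for $Y$, and no $(s-1)$-dimensional intersection of two of them is contained in $D$.
\end{definition}

\begin{lemma}\label{lem:grid}
For large $B$, every cover has an adapted grid of dimension $s$.
\end{lemma}
\begin{proof}
Choose the $m-s$ linear forms over $\FF_{q^r}$ uniformly and independently. The forms defining any one component are again uniform and independent. By Lemma~\ref{lem:good}, that component fails to be good with probability at most $B^{O(1)}q^{-r}$.

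Each remaining condition involves at most two conjugates of each form. We may take these to be $x$ and $x^{(q^a)}$ with $1\leq a\leq r/2$, where $x^{(q^a)}$ is obtained by raising the coefficients to the power $q^a$. The condition then follows from the nonvanishing of a polynomial of degree $O(Bq^{r/2})$ in the coefficients. For independence this polynomial is a minor. For an intersection of two components it is the value of $\Delta$ at the vector of maximal minors of the forms, to which we add one auxiliary form if $s=2$.

These polynomials can be chosen to be nonzero over $\KK$. In the first case, $x$ and $x^{(q^a)}$ can span any two-dimensional space of forms defined over $\FF_q$. In the second case, $x$, $x^{(q^a)}$ and the other forms can be chosen to be independent and to vanish at a given general point of $X$. So the total probability of failure is at most $r^{O(1)}B^{O(1)}q^{-r/2}<1$.
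\end{proof}

We mark with a prime the objects attached to a second cover $Y'$.

\begin{definition}
Two covers $Y$ and $Y'$ are \emph{$t$-close} along a grid $V$ if $V$ is adapted to both, $\Delta$ and $\Delta'$ have the same degree and are congruent modulo $\af^t$, and the restrictions of $Y$ and $Y'$ to $V\setminus D$ are isomorphic.
\end{definition}

\begin{lemma}\label{lem:count}
Suppose that $j\asymp B$. Let $\Yc$ be a set of pairwise non-isomorphic covers whose branch divisors are defined over $\FF_q$. Suppose that any two members that are $t$-close along a grid of dimension $s$ have the same branch divisor. Then
\[ \log_q|\Yc|\leq(1+o(1))\,\frac{j^{m-s}B^s}{(m-s)!\,s!}. \]
\end{lemma}
\begin{proof}
To each member we attach an adapted grid $V$, the degree $b$, the class of $\Delta\in\FF_q[x_0,\dots,x_m]$ modulo $\af^t$, and the restriction of the cover to $V\setminus D$. By hypothesis and Lemma~\ref{lem:line}, at most $(n!)^B$ members have the same data.

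There are $q^{O(r)}$ grids. An \'etale cover of $V\setminus D$ is determined by its restrictions to the components and by gluing maps over their pairwise intersections, which are connected or empty. By Lemma~\ref{lem:line}, this leaves $\exp(O(Br^{2m}))$ possibilities. All these factors are $q^{o(B^m)}$.

Finally, $S/\af$ is a free module of rank $r^{m-s}$ over a polynomial ring in $s+1$ variables, and $\af^i/\af^{i+1}$ is free over $S/\af$ on the monomials of degree $i$ in the $F$'s. Hence
\[ \dim(S/\af^t)_b\leq\binom{t+m-s-1}{m-s}r^{m-s}\binom{B+s}{s}.\qedhere \]
\end{proof}

\subsection{The order of contact}
\begin{proposition}\label{prop:contact}
Let $Y$ and $Y'$ be $2$-transitive covers that are $1$-close along a grid $V$, with $D\neq D'$. Suppose that $\Delta'\in\af^{t_\alpha}+(\Delta_\alpha)$ for each $\alpha$, where $t_\alpha\geq1$. Then
\[ \sum_\alpha\frac{w_\alpha}{r\,t_\alpha}\geq n-1. \]
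\end{proposition}
\begin{proof}
Let $Z$ be the surface cut out by $m-s-1$ general linear combinations of the $F_i$, together with a general hyperplane if $s=2$. Then $C=V\cap Z$ is a divisor of class $rH$ on $Z$, and it consists of $r^{m-s}$ good lines. In this proof we use ordinary intersection numbers, so $C^2=r^{m-s+1}$.

The differentials of the $F_i$, restricted to the hyperplane if $s=2$, are independent at the smooth points of $C$. They satisfy a single relation at each of its finitely many singular points. So $Z$ is smooth along the ample divisor $C$. Being a complete intersection with finitely many singular points, it is normal and integral. The singular points of $C$ are not on $D$.

Let $Y_Z$ and $Y'_Z$ be the normalized pullbacks of the two covers to $Z$. They are integral by Lemma~\ref{lem:line}. Every component of $D\cap Z$ meets $C$, so by \eqref{eq:local} the branch curve of $Y_Z$ is $D\cap Z$, and likewise for $Y'_Z$. These curves differ because $Z$ is general, so $Y_Z\not\cong Y'_Z$ over $Z$.

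Consider the monodromy action on pairs of sheets, one from each cover. On a line of $C$ it restricts to the diagonal action of a $2$-transitive group, which has just two orbits. The full group does not preserve the diagonal, so it is transitive. Hence the normalization $T$ of $Y_Z\times_ZY'_Z$ is integral, and $g\colon T\to Z$ has degree $n^2$.

Write $g^*C=C_0+C_1$, where $C_0$ is the closure of the graph of the isomorphism over $C\setminus D$. The curves $C_0$ and $C_1$ meet only over $C\cap D$. At a point of $C\cap D_\alpha$, choose formal coordinates on $Z$ in which $C$, $D$ and $D'$ are given by $x=0$, $y=0$ and $y=\gamma(x)$. Then $\tau=\operatorname{ord}\gamma\geq t_\alpha$. By \eqref{eq:local}, a pair of matching cycles of length $e$ contributes the surface
\[ u^e-u'^{\,e}=\gamma(x), \]
on which we may take $C_0$ to be $x=u-u'=0$. If $\gamma\neq0$, this surface is normal and $\Div(u-u')=\tau C_0$. Each of the $e-1$ other branches over $x=0$ then meets $C_0$ with multiplicity $1/\tau$. If $\gamma=0$, normalization separates the branches. Therefore
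\[ C_0\cdot C_1\leq r^{m-s}\sum_\alpha\frac{w_\alpha}{t_\alpha}. \]
On the other hand, $C_0\cdot g^*C=nC^2$ and $(g^*C)^2=n^2C^2$. The Hodge index theorem gives $C_0^2\leq C^2$, and so $C_0\cdot C_1\geq(n-1)r^{m-s+1}$.
\end{proof}

\subsection{Contact along rigid components}
Along a grid of planes, the rigid components have twice the expected contact.

\begin{proposition}\label{prop:double}
If $Y$ and $Y'$ are $t$-close along a grid $V$ of dimension $2$, then $\Delta'\in\af^{2t}+(\Delta_I)$.
\end{proposition}
\begin{proof}
Put $G=\Delta'-\Delta\in\af^t$. The isomorphism over $V\setminus D$ is one of \'etale covers, so it lifts uniquely to an isomorphism $\iota\colon\Ac'/\af^{2t}\to\Ac/\af^{2t}$ away from $D$.

Let $\xi$ be a generic point of $D\cap V$. It lies on a single plane and in the smooth loci of $D$ and $D'$. In suitable coordinates \eqref{eq:local} at $\xi$,
\[ \iota(u')=u\,(\Delta'/\Delta)^{1/e}=u\Big(1+\frac G{e\Delta}\Big). \]
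Thus $\iota=(1+(G/\Delta)\varrho)\circ\iota_0$, where $\iota_0$ is the isomorphism of modules sending $u'^{\,c}$ to $u^c$ for $0\leq c<e$.

In particular, $\iota$ and its inverse are regular at $\xi$ modulo $\af^t$. The sheaves $\Ac$ and $\Ac'$ are locally free along $V$, and each $\Oc/\af^i$ is Cohen--Macaulay of dimension $2$. So $\iota$ extends to an isomorphism $\Ac'/\af^t\to\Ac/\af^t$ on all of $V$. Near a given point of $V$, lift it to an isomorphism of modules $\gamma\colon\Ac'\to\Ac$, and put
\[ \psi=\Delta\,(\iota\gamma^{-1}-1). \]
At $\xi$ we have $\iota_0\gamma^{-1}\equiv1$ modulo $\af^t$, and hence $\psi=G\varrho+\Delta(\iota_0\gamma^{-1}-1)$. So $\psi$ is regular at each $\xi$, and therefore it is a regular endomorphism of $\Ac/\af^{2t}$. Moreover,
\[ \dot\Delta\,\psi\equiv G\,\Theta\pmod{\af^{2t}+(\Delta)}. \]
Indeed, this holds at each $\xi$, and $\Oc/(\af^{2t},\Delta)$ has no embedded points. In the notation of \eqref{eq:J}, we have shown that $G\Theta$ vanishes in $\Mc/\af^{2t}\Mc$.

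The sheaves $\Nc$ and $\Oc/\Jc_I$ are supported on $\Delta=\dot\Delta=0$, which has codimension $2$ and meets $V$ in a finite set. By condition (2), at these points they are zero or Cohen--Macaulay of dimension $m-2$. So $F_1,\dots,F_{m-2}$ is a regular sequence on both. It follows that $\operatorname{Tor}_1(\Nc,\Oc/\af^{2t})=0$, and \eqref{eq:J} gives
\begin{equation}\label{eq:inJ}
\Delta'\in\Jc+\af^{2t}\Oc.
\end{equation}

Suppose that $\Delta'\in\af^{t'}+(\Delta_I)$ for some $t'$ with $t\leq t'<2t$. This holds for $t'=t$. Write
\[ \Delta'\equiv\sum_{|\beta|=t'}G_\beta F^\beta\pmod{\Delta_I},\qquad\deg G_\beta=b-rt'\leq b-j. \]
By \eqref{eq:inJ} and the regularity of the $F_i$ on $\Oc/\Jc_I$, each $G_\beta$ is a section of $\Jc_I\Oc_V$. Condition (3), which also applies to sections of lower degree, shows that $G_\beta$ is divisible by $\Delta_I$ on each plane. The ideal $\af+(\Delta_I)$ is radical, since it defines a generically reduced complete intersection. So it contains $G_\beta$, and $\Delta'\in\af^{t'+1}+(\Delta_I)$. The result follows by induction.
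\end{proof}

\section{Proofs of Theorem \ref{thm:main}, Corollary \ref{cor:local} and Theorem \ref{thm:alldim}}\label{sec:proofs}
It remains to count the covers with a small generator and to combine the estimates. For a positive integer $k$ put $\Lambda(k)=h(2k)+\dots+h(nk)$, so that there are $q^{\Lambda(k)}$ polynomials \eqref{eq:poly}.

\subsection{Squarefree discriminants}
\begin{lemma}\label{lem:sqfree}
A polynomial \eqref{eq:poly} with squarefree discriminant defines an $S_n$-extension with $B_Y=n(n-1)k$. Each such extension comes from exactly $q-1$ polynomials. The number of polynomials with squarefree discriminant is at least $q^{\Lambda(k)-O(k)}$ if $p\mid k$, and it is $(1-o(1))q^{\Lambda(k)}$ if $m\geq3$.
\end{lemma}
\begin{proof}
An order with squarefree discriminant is maximal, so $\Ac=\bigoplus_{i=0}^{n-1}\Oc(-ik)$. Since $h^0(\Ac)=1$, the monodromy group is transitive. It is generated by transpositions because $X$ is simply connected, so it is $S_n$. The sections of $\Ac_0(k)$ are the multiples of $Z$. The nonzero multiples have distinct minimal polynomials, as the extension has no nontrivial automorphisms.

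The discriminant of $P$ is squarefree if it is so on one line. When $p\mid k$, the discriminant of $Z^n-nZ+x^{nk}+x$ is squarefree of degree $n(n-1)k$. Prescribing this restriction to a fixed line gives the first estimate.

Now let $m\geq3$. Joining points of degree $s$ on two skew rational lines gives a line over $\FF_{q^s}$ whose $s$ conjugates are disjoint. For large $k$, the restrictions of the $a_i$ to this line are uniformly distributed among binary forms over $\FF_{q^s}$. Poonen \cite[Theorem 3.4]{Poonen} proved that a squarefree polynomial in several variables over $\FF_{q^s}[x]$ takes squarefree values with density equal to the product of the local densities, in boxes all of whose sides tend to infinity. For the discriminant, the local density at a prime $\mathfrak p$ is $1-O(|\mathfrak p|^{-2})$. The discriminant vanishes at infinity with probability $O(q^{-s})$. So it is squarefree on the line with probability $1-O(q^{-s})-o(1)$. Now let $s\to\infty$.
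\end{proof}

\subsection{Nearly monogenic covers}
A large index forces the constant term of a polynomial into a few small congruence classes.

\begin{lemma}\label{lem:index}
Let $O$ be a discrete valuation ring with valuation $v$ and residue characteristic $p>n$. Let $P=Z^n+a_2Z^{n-2}+\dots+a_n\in O[Z]$ be separable, with a root of valuation less than $1$. Let $\nu$ be the colength of $O[Z]/(P)$ in its normalization. Then some root $\gamma$ of $P'$ satisfies
\[ v(P(\gamma))\geq\frac{2\nu}{n-1-1/n}. \]
\end{lemma}
\begin{proof}
Let $\tau<1$ be the least valuation of a root of $P$. Every critical value has valuation at least $n\tau$, and we claim that one has valuation exactly $n\tau$. Otherwise, rescaling $Z$ and reducing would give a monic polynomial other than $Z^n$, with no term in $Z^{n-1}$, all of whose critical values vanish. This is impossible for $p>n$.

Let $\sigma\geq n\tau$ be the largest valuation of a critical value, and let $\delta$ be the valuation of the discriminant of the normalization. If $\tau>0$ there is ramification, so $\delta\geq\tau$ in all cases. Up to a unit, the discriminant of $P$ is the product of the $n-1$ critical values. Hence
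\[ 2\nu\leq(n-2)\sigma+n\tau-\delta\leq(n-2)\sigma+(n-1)\tau\leq(n-1-\tfrac1n)\sigma.\qedhere \]
\end{proof}

\begin{proposition}\label{prop:near}
Let $m\geq(2n)^{15}$. Among the extensions counted by $N_n(n(n-1)k)$, only $o(q^{\Lambda(k)})$ are nearly monogenic without being defined by a polynomial \eqref{eq:poly} with squarefree discriminant.
\end{proposition}
\begin{proof}
Choose a nonzero section $z$ of $\Ac_0(d)$ over $\FF_q$, with $d$ minimal. It generates the extension and is not divisible by any nonconstant form. Its minimal polynomial $P$ has coefficients $a_i$ of degree $id$. The cases $d<k$ contribute $o(q^{\Lambda(k)})$, and so does the case $d=k$, by Lemma~\ref{lem:sqfree}.

Suppose that $d>k$, and put $y=d-k_Y$. Since $k_Y\leq k$, we have $1\leq y\leq k/(2n)$ and $d\leq k+y$. The index of the order generated by $z$ is an effective divisor of degree $\binom n2y$. Fix this divisor and $a_2,\dots,a_{n-1}$, which determine $P'$. At each prime of the index, fix also the root $\gamma$ given by Lemma~\ref{lem:index}; there are $q^{O(y)}$ choices for these roots. Any two possible values of $a_n$ are then congruent modulo a fixed form of degree at least
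\[ \frac{n(n-1)y}{n-1-1/n}\geq ny+\frac yn. \]
As $nd\leq nk+ny$, there are at most $q^{h(nk-y/n)}$ such values. So for given $d$ and $y$, the logarithm to base $q$ of the number of extensions is at most
\[ h\Big(\tbinom n2y\Big)+\sum_{i=2}^{n-1}h(ik+iy)+h\Big(nk-\frac yn\Big)+O(y). \]
All arguments of $h$ but the last are at most $(n-\frac12)k$, and the last is at least $(n-\frac14)k$. By the mean value theorem, the expression is at most
\[ \Lambda(k)+y\Big(n^2h'\big((n-\tfrac12)k\big)-\tfrac1n\,h'\big((n-\tfrac14)k\big)+O(1)\Big). \]
Our bound on $m$ gives $n^3(n-\frac12)^{m-1}<(n-\frac14)^{m-1}$. So for large $k$ this is at most $\Lambda(k)-ck^{m-1}$, with $c>0$. There are $O(k^2)$ pairs $(d,y)$, and the result follows.
\end{proof}

\subsection{Conclusion}
The geometric monodromy group of an $S_n$-extension is a normal subgroup with cyclic quotient, so it is $S_n$ or $A_n$. Base change to $\KK$ therefore gives a cover. At most $n$ extensions give the same cover, since a cover has at most $n$ automorphisms.

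The cover is $2$-transitive unless $n=3$ and the group is $A_3$. In that case $b=B_Y/2$, so by Lemma~\ref{lem:line} there are at most $q^{h(B/2)+O(B)}$ such extensions with $B_Y\leq B$. This is within the upper bound of Theorem~\ref{thm:alldim}, and for $B=6k$ it is $o(q^{\Lambda(k)})$. So we may restrict to $2$-transitive covers.

\begin{proof}[Proof of Theorem \ref{thm:alldim}]
Let $t$ be the least integer with $rt>B/(n-1)$. By Proposition~\ref{prop:contact}, with every $t_\alpha$ equal to $t$, two covers that are $t$-close along a grid of dimension $1$ have the same branch divisor. Lemma~\ref{lem:count} gives the upper bound.

For the lower bound, apply Lemma~\ref{lem:sqfree} with $k$ the largest multiple of $p$ such that $n(n-1)k\leq B$, and use the inequalities
\[ \sum_{i=2}^ni^m\geq\frac{n^{m+1}-1}{m+1}\geq\frac{(n-1)n^m}{m+1}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
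Put $B=n(n-1)k$. Let $\Yc$ be the set of $2$-transitive covers that come from extensions counted by $N_n(B)$ and are not nearly monogenic. By Lemma~\ref{lem:sqfree} and Proposition~\ref{prop:near}, it suffices to show that $|\Yc|=o(q^{\Lambda(k)})$.

Let $t$ be the least integer with $j=rt\geq(1-\eta)nk$. By Theorem~\ref{thm:structure}, we can choose for each $Y\in\Yc$ a $j$-rigid set $I$ with $w(I)>2\eta B_Y$. Suppose that $Y,Y'\in\Yc$ are $t$-close along a grid of dimension $2$ and that $D\neq D'$. By Proposition~\ref{prop:double}, we may apply Proposition~\ref{prop:contact} with $t_\alpha=2t$ for $\alpha\in I$ and $t_\alpha=t$ otherwise. This gives
\[ n-1\leq\frac{B_Y-w(I)/2}{j}<\frac{(1-\eta)B}{j}\leq n-1, \]
a contradiction. So Lemma~\ref{lem:count} applies, and
\[ \log_q|\Yc|\leq(1+o(1))\,(1-\eta)^{m-2}(n-1)^2\binom m2\cdot\frac{(nk)^m}{m!}. \]
Since $\eta=1/(144n^{14})$, we have $(1-\eta)^{m-2}(n-1)^2\binom m2<1$ for $m\geq(2n)^{15}$. As $\Lambda(k)\geq(nk)^m/m!$, we get $|\Yc|=o(q^{\Lambda(k)})$. The formula for $\log_qN_n(B)$ follows because $N_n$ is nondecreasing.
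\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:sqfree}, replacing the random extension by a uniformly random polynomial \eqref{eq:poly} changes each probability by $o(1)$. For large $k$, the values of the $a_i$ at a fixed finite set of closed points are uniform and independent. The fiber over each point is therefore defined by a uniformly random monic polynomial with no term in $Z^{n-1}$. Since $p\nmid n$, translating $Z$ shows that this last condition does not affect the distribution of the fiber.
\end{proof}

\end{document}
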